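# One more vanishing line for the $E_\infty$-homology of general linear groups, and optimal homological stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the main theorems of Galatius, Kupers and Randal-Williams on the $E_\infty$-homology of general linear groups. For an algebraically closed field $F$ and finite coefficients we extend their range by one degree in every rank. This gives the optimal stability range $H_d(GL_n(F),GL_{n-1}(F);\mathbb Z/m)=0$ for $d<2n$. It also gives the Friedlander–Milnor conjecture for $GL_n(\mathbb C)$ and $SL_n(\mathbb C)$ in degrees at most $2n$, including $H_4(SL_2(\mathbb C))$. For all connected semi-local rings with infinite residue fields we prove Rognes' connectivity conjecture and the conjecture of Galatius–Kupers–Randal-Williams on double Steinberg coinvariants.

## 1. Introduction

Call a commutative ring *admissible* if it is connected and semi-local with infinite residue fields. For such a ring $A$ and a coefficient ring $\Bbbk$, let $\mathbf R_\Bbbk$ be the non-unital graded $E_\infty$-algebra of [GKRW], with $\Bbbk[BGL_n(A)]$ in rank $n\ge1$. It maps to the commutative algebra $\mathbf N_\Bbbk$, which is $\Bbbk$ in each rank $n\geq 1$.

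### Previously known results

Theorem A of [GKRW] says that $H^{E_\infty}_{n,d}(\mathbf R_\mathbb Z)=0$ for $d<2n-2$. Their Theorem B computes the groups with $d=2n-2$ when $A$ is an infinite field. For such fields both theorems follow from [GKRW, Cor. 6.11]:
$$H^{E_\infty}_{n,d}(\mathbf N_\mathbb Z,\mathbf R_\mathbb Z)=0\quad\text{for }d<2n.\tag{1}$$
To my knowledge, the best further results are the following.

* **The next line.** Kupers, Rudenko and Sierra [KRS] give a presentation of the rational groups $H^{E_\infty}_{n,2n-1}(\mathbf R_\mathbb Q)$ for fields.
* **Stability.** For algebraically closed $F$, one has $H_d(GL_n(F),GL_{n-1}(F);\mathbb Z/p)=0$ for $d<5n/3$ [GKRW, Thm. F(iii)]. With Suslin's stable theorem [S], this gives the Friedlander–Milnor conjecture [M] for $GL_n(\mathbb C)$ in degrees $d<(5n+2)/3$. For algebraic closures of finite fields the homology is known by work of Quillen. Proofs of the conjecture in all degrees have been announced (by Morel, and in arXiv:1511.06101), but I know of no published one and use none.
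* **The critical line for rings.** For admissible rings, (1) is known for $n\le3$ [GKRW, Thm. 7.7]. The general case would follow from [GKRW, Conj. 7.8].
* **Rognes' conjecture.** Rognes [R] conjectured that for local $A$ the stable building $\mathbf D(A^n)$ has no homology below degree $2n-2$. For admissible rings this implies Theorem A of [GKRW] by taking homotopy orbits. It is known for fields [MPW], for semi-local PIDs with infinite residue fields, and for local rings when $n\le2$; see [BMP, §1].

### New results

**Theorem A.** *Let $F$ be an algebraically closed field of any characteristic. Then $H_1(GL_n(F);\mathrm{St}(F^n)\otimes \mathrm{St}(F^n))$ is divisible for all $n\geq1$. For $A=F$ and every prime $p$,*
$$H^{E_\infty}_{n,d}(\mathbf N_{\mathbb F_p},\mathbf R_{\mathbb F_p})=0\quad\text{for }d\le 2n.$$

**Theorem B.** *For $F$ algebraically closed and $m\ge2$,*
$$H_d(GL_n(F),GL_{n-1}(F);\mathbb Z/m)=0\quad\text{for }d<2n.$$
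*For $F=\mathbb C$ this range is optimal for every $n$ and $m$.*

**Corollary C.** *Let $G$ be $GL_n(\mathbb C)$ or $SL_n(\mathbb C)$, and let $G^\delta$ be $G$ with the discrete topology. Then $H_d(BG^\delta;\mathbb Z/m)\to H_d(BG;\mathbb Z/m)$ is an isomorphism for $d\le 2n$.*

**Theorem D.** *Let $A$ be any admissible ring and $n\ge1$.*

1. *$H_d(\mathbf D(A^n))=0$ for $d<2n-2$.*
2. *The double Steinberg module $\mathrm{St}^2(A^n)$ is a cyclic $GL_n(A)$-module with coinvariants $\mathbb Z$. Statement (1), and hence Theorem B of [GKRW], holds for $A$.*

Local rings with finite residue field are not treated here.

### Method and credit

The tensors $I(v)$ of §3 come from Goncharov's differential equation for iterated integrals. Over fields, Charlton, Radchenko and Rudenko [CRR] showed that such elements generate $\mathrm{St}\otimes\mathrm{St}$. Section 4 is an integral variant of the "decomposition relations" of [KRS]. Proposition 2.2 extends the main lemma of [MPW] beyond PIDs, using the complementation argument of [BW].

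The main new step is Theorem 6.1, a homotopy invariance theorem proved by lowering degrees of polynomials. For $n=2$ this strategy goes back to the proof by Dupont and Sah [DS] that the pre-Bloch group is divisible. The rigidity argument that follows it is in the style of Suslin.

## 2. Buildings

Let $A$ be admissible, so that finitely generated projective modules are free. Let $V$ be free of rank $n\ge1$. A finite family of submodules is *compatible* if $V$ has a basis such that every member is spanned by a subset of it.

The building $D^k(V)$ is the $k$-fold simplicial pointed set whose non-basepoint simplices are the compatible $k$-tuples of flags $0=U_0\subseteq\dots\subseteq U_q=V$. A face map deletes a term, and gives the basepoint if the result no longer runs from $0$ to $V$ [GKRW, §5.1]. We have
$$H_d(\mathbf D(V))=\operatorname{colim}_k\tilde H_{d+k}(D^k(V)).$$

By [GKRW, Thm. 7.1], the reduced homology of $D^1(V)$ is concentrated in degree $n$, and that of $D^2(V)$ in degree $2n$. These groups are $\mathrm{St}(V)$ and $\mathrm{St}^2(V)$. Over a field, $\mathrm{St}^2=\mathrm{St}\otimes\mathrm{St}$ [GKRW, Prop. 6.3].

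For a compatible family $\tau$, let $D^k(V)_\tau$ consist of the tuples whose union with $\tau$ is compatible. Call $V=\bigoplus V_i$ *$\tau$-adapted* if $X=\bigoplus(X\cap V_i)$ for all $X\in\tau$. We then also write $\tau$ for the induced family in each $V_i$.

**Lemma 2.1.** *Let $\tau$ be compatible.*

*(a) If $V=\bigoplus V_i$ is $\tau$-adapted, then $\tau\cup\{V_i\}_i$ is compatible.*

*(b) If each member of a chain $U_1\subset\dots\subset U_r$ is compatible with $\tau$, then so is the whole chain.*

*Proof.* (a) Let $\mathcal L$ be the finite lattice generated by $\tau,0,V$ under sum and intersection. For $X\in\mathcal L$, let $X^-$ be the sum of the members properly contained in $X$. A common basis shows that the modules $X/X^-$ are free and that their ranks add up to $n$.

The projections to the $V_i$ preserve all members of $\mathcal L$. Hence $X/X^-=\bigoplus_i(X\cap V_i)/(X^-\cap V_i)$. These summands are projective, so free. Lift a basis of each to $X\cap V_i$. By induction, each $X\in\mathcal L$ is spanned by the lifts chosen for the members contained in $X$. In particular the $n$ lifts span $V$, so they form the required basis.

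(b) Write $U_j=e_jV$ with $e_j$ an idempotent preserving every member of $\tau$, and put $U_{r+1}=V$. Since $e_j$ preserves $X\cap U_{j+1}$ for $X\in\tau$, the decomposition $V=U_1\oplus\bigoplus_j(U_{j+1}\cap\ker e_j)$ is adapted. Apply (a). ∎

**Proposition 2.2.** *Let $G$ be a flag $0=G_0\subsetneq\dots\subsetneq G_r=V$, and let $k\ge1$. Direct sum of flags gives a homology isomorphism*
$$\bigvee D^k(V_1)\wedge\dots\wedge D^k(V_r)\longrightarrow D^k(V)_G,$$
*where the wedge runs over the decompositions with $G_i=V_1\oplus\dots\oplus V_i$.*

*Proof.* It suffices to check this with the last $k-1$ simplicial degrees fixed. Both sides then split as wedges over the tuples $\tau$ of the last $k-1$ flags. By Lemma 2.1(a), the $\tau$-summand of the map is
$$\bigvee_{\tau\text{-adapted}}D^1(V_1)_\tau\wedge\dots\wedge D^1(V_r)_\tau\longrightarrow D^1(V)_{\tau\cup G}.$$
We show that this is a homology isomorphism for any family $\tau$ with $\tau\cup G$ compatible. It is enough to treat $r=2$: apply that case to $G_{r-1}$ and the family $\tau\cup\{G_1,\dots,G_{r-2}\}$, then use induction inside $G_{r-1}$.

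So let $G$ be $0\subset W\subset V$. Let $\mathcal P$ be the poset of proper nonzero submodules compatible with $\tau\cup\{W\}$. By Lemma 2.1(b), the normalised reduced chain complex of the target is the augmented chain complex of $\mathcal P$, shifted by two.

Let $\mathcal Q\subset\mathcal P$ consist of the elements that are not complements of $W$. We claim that $\mathcal Q$ is contractible. Its subposet $\mathcal Q_1=\{U:U+W\ne V\}$ is contractible, via $U\le U+W\ge W$. If $U\in\mathcal Q\setminus\mathcal Q_1$, then $U\cap W\neq0$, and $(\mathcal Q_1)_{\le U}$ is contractible via $U'\le U'+(U\cap W)\ge U\cap W$. Quillen's fibre lemma proves the claim.

We may therefore divide by the chains in $\mathcal Q$. The complements $C\in\mathcal P$ are those for which $W\oplus C$ is adapted, and they are pairwise incomparable. Identifying $U\supseteq C$ with $U\cap W$, the quotient complex is
$$\bigoplus_C\tilde C_*(D^1(C)_\tau)\otimes\tilde C_*(D^1(W)_\tau).$$
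The Eilenberg–Zilber product of a flag in $W$ and a flag in $C$ is the signed sum of their shuffles. Exactly one shuffle passes through a complement of $W$, namely the one that exhausts $C$ first. So the composite from $\bigoplus_C \tilde C_*(D^1(W)_\tau)\otimes\tilde C_*(D^1(C)_\tau)$ to the quotient complex is an isomorphism. ∎

**Proof of Theorem D(1).** We show that $\tilde H_d(D^k(V))=0$ for $d<2n+k-2$ and $k\ge2$. The case $k=2$ was quoted above. Filter the chains of $D^{k+1}(V)$ by the length $r\ge1$ of the last flag $G$. The graded pieces are the chains of $D^k(V)_G$, shifted by $r$. By Proposition 2.2 and induction, their homology lies in degrees at least $r+2n+r(k-2)\ge 2n+k-1$. ∎

A *line* is a summand of rank one. A *frame* is an ordered decomposition $V=L_1\oplus\dots\oplus L_n$ into lines. We regard it as the word $L_1\otimes\dots\otimes L_n\in\mathbb Z[\text{lines}]^{\otimes n}$. If $L\oplus L'$ is a summand of rank two, put
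$$\partial(L\otimes L')=(L,\,L\oplus L')-(L',\,L\oplus L')$$
in the free abelian group on pairs (line, plane). For other pairs put $\partial(L\otimes L')=0$.

**Proposition 2.3.** *$\mathrm{St}^2(V)$ is naturally the group of integer combinations of frames that are killed by $\partial$ in each pair of adjacent positions.*

*Proof.* Use the same filtration on $D^2(V)$. By Proposition 2.2, the $E^1$-page is a single row with terms $\bigoplus\mathrm{St}(V_1)\otimes\dots\otimes\mathrm{St}(V_r)$, summed over ordered decompositions of $V$. By associativity of the product, $d^1$ is the alternating sum of the multiplications of adjacent factors.

Thus $\mathrm{St}^2(V)$ is the kernel of $d^1$ on the term $r=n$, which is free on frames. The $n-1$ multiplications land in different summands. The product of the generators of $\mathrm{St}(L)$ and $\mathrm{St}(L')$ is $L-L'$ in $\mathrm{St}(L\oplus L')\subset\mathbb Z[\text{lines in }L\oplus L']$. ∎

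## 3. Generators of the double Steinberg module

Let $z\mapsto[z]$ be any function from an abelian group $M$ to an abelian group $\Lambda$. For $z\in M^n$, let $z^{(i)}$ be $z$ with its $i$th entry omitted. Define $I(z)\in\Lambda^{\otimes n}$ by $I(\emptyset)=1$ and
$$I(z)=[z_1]\otimes I(z^{(1)})+\sum_{i=1}^{n-1}[z_{i+1}-z_i]\otimes\big(I(z^{(i+1)})-I(z^{(i)})\big).\tag2$$
View $z$ as a homomorphism $\mathbb Z^n\to M$. Expanding (2) gives a universal formula
$$I(z)=\sum_{b\in B}a_b\,[z(b_1)]\otimes\dots\otimes[z(b_n)],\qquad a_b\in\mathbb Z.$$
Induction shows the following.

* **(P1)** $B$ is a finite set of ordered bases of $\mathbb Z^n$. Each vector $b_k$ has the form $e_i$ or $e_j-e_i$, and $b_n$ has the form $e_i$.
* **(P2)** The only $b\in B$ containing no difference $e_j-e_i$ is $(e_1,\dots,e_n)$, and its coefficient is $1$.
* **(P3)** $\sum_b a_b=1$.

Let $r$ be an antisymmetric homomorphism out of $\Lambda\otimes\Lambda$. Call a tensor *$r$-flat* if $r$ kills it in each pair of adjacent positions. Write $*$ for the shuffle product, without signs. A shuffle product of flat tensors is flat, because the terms in which $r$ receives one letter from each factor cancel in pairs.

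**Lemma 3.1.** *Put $z_0=0$ and $\lambda_{ij}=[z_j-z_i]$. Suppose that*
$$T(a,b,c):=r(\lambda_{ab}\otimes\lambda_{ac}+\lambda_{ac}\otimes\lambda_{bc}+\lambda_{bc}\otimes\lambda_{ab})$$
*vanishes for all $0\le a<b<c\le n$. Then $I(z)$ is $r$-flat.*

*Proof.* By induction, only the first two positions need checking. Put $\lambda_{i,n+1}=0$ and $\theta_i=\lambda_{i-1,i}-\lambda_{i,i+1}$, so that $I(z)=\sum\theta_i\otimes I(z^{(i)})$. Expand once more, and collect the terms in which entries $i<j$ have been omitted.

If $j>i+1$, the coefficient is $\theta_i\otimes\theta_j+\theta_j\otimes\theta_i$, which $r$ kills. If $j=i+1$, put $(a,b,c,d)=(i-1,i,i+1,i+2)$. The coefficient is then
$$(\lambda_{ab}-\lambda_{bc})\otimes(\lambda_{ac}-\lambda_{cd})+(\lambda_{bc}-\lambda_{cd})\otimes(\lambda_{ab}-\lambda_{bd}).$$
Its image under $r$ is $T(a,b,c)-T(b,c,d)=0$. When $d=n+1$, the second term vanishes trivially. ∎

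Now suppose that $\Lambda=\Lambda_1\oplus\Lambda_0$, with $\Lambda_1$ free on a set $J$. The *normal part* of a tensor in $\Lambda^{\otimes n}$ is its projection to $\bigoplus_k\Lambda_1^{\otimes k}\otimes\Lambda_0^{\otimes(n-k)}$. The next lemma is an algebraic form of the usual fibration property of iterated integrals.

**Lemma 3.2.** *For $\alpha\in J$, let $r_\alpha:\Lambda\otimes\Lambda\to\Lambda_0$ be antisymmetric. Assume that $r_\alpha(\Lambda_0\otimes\Lambda_0)=0$, and that $r_\alpha(\beta\otimes u)=\delta_{\alpha\beta}u$ for $\beta\in J$ and $u\in\Lambda_0$. Then a tensor that is flat for all $r_\alpha$ is determined by its normal part.*

*Proof.* Suppose a nonzero flat tensor has zero normal part. Decompose it according to patterns in $\{0,1\}^n$. Among its nonzero components with the fewest zeros in their pattern, choose one for which the sum of the positions of the zeros is largest. Its pattern is not normal, so it reads $01$ at some positions $i,i+1$.

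Apply $r_\alpha$ there, and project to the same pattern in the other positions. The components reading $11$ and $10$ vanish by our choice, and $r_\alpha$ kills the one reading $00$. So every $r_\alpha$ kills the chosen component. But on that component $-r_\alpha$ extracts the coefficient of $\alpha$ in position $i+1$, a contradiction. ∎

Take $M=V$, let $\Lambda$ be free on the lines of $V$, and put $[v]=Av$ for unimodular $v$. For any ordered basis $v$, Lemma 3.1 with $r=\partial$ shows that $I(v)\in\mathrm{St}^2(V)$.

Given a functional $h:V\to A$, call a line $L$ *transverse* if $h(L)=A$ and *vertical* if $h(L)=0$. If all lines of a frame $\mathbf L$ are transverse, let $\mathbf L/h$ be the basis spanning these lines on which $h$ equals $1$.

**Proposition 3.3.** *Let $\omega=\sum c_{\mathbf L}\mathbf L\in\mathrm{St}^2(V)$. Suppose that every line occurring in $\omega$ is transverse or vertical, and that the last line of each frame is transverse. Then*
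$$\omega=\sum_{\mathbf L\text{ transverse}}c_{\mathbf L}\,I(\mathbf L/h).$$

*Proof.* Let $J$ be the set of transverse lines, and let $\Lambda_0$ be free on the vertical lines. Define $r_\alpha$ as $\partial$ followed by the map sending $(L,\Pi)$ to $\Pi\cap\ker h$ if $L=\alpha$, and to $0$ otherwise. These maps satisfy the hypotheses of Lemma 3.2, and both sides of the formula are flat.

By (P1), every word on either side ends in a transverse line. So the normal parts consist of the entirely transverse words, and these agree by (P2). ∎

**Corollary 3.4.** *The elements $I(v)$ generate $\mathrm{St}^2(V)$. It is a cyclic $GL(V)$-module, and the sum of coefficients gives an isomorphism $\mathrm{St}^2(V)_{GL(V)}\cong\mathbb Z$.*

*Proof.* An element $\omega$ involves finitely many lines. Over each of the infinite residue fields, choose a functional that is nonzero on all of them. The Chinese remainder theorem gives an $h$ making all these lines transverse, and Proposition 3.3 applies. The remaining claims follow from (P3) and the transitivity of $GL(V)$ on ordered bases. ∎

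Let $v'$ and $v''$ be bases of complementary summands. Applying Proposition 3.3 with $h=1$ on both gives
$$I(v')*I(v'')=\sum_{v\text{ a shuffle of }v',v''}I(v).\tag3$$

## 4. The first homology group

All fields below are infinite. For a field $K$ and $y\in(K^\times)^n$, put
$$B(y)=\{b\in B: y(b_k)\ne0\text{ for all }k\}.$$
Regard $y$ as a functional on $K^n$, and let $e$ be the standard basis. By (P1) and Proposition 3.3,
$$I(e)=\sum_{b\in B(y)}a_b\,I(b/y),\qquad\text{and so by (P3)}\qquad\sum_{b\in B(y)}a_b=1.\tag4$$
Write $x(b)/y(b)$ for the tuple with entries $x(b_k)/y(b_k)$.

**Definition.** $\mathcal C_n(K)$ is the abelian group generated by symbols $\langle x\rangle$, for $x\in(K^\times)^n$, subject to two families of relations.

* **(D)** If $x,y\in(K^\times)^n$ satisfy $x_i=x_j\Rightarrow y_i=y_j$, then
$$\langle x\rangle-\langle y\rangle=\sum_{b\in B(y)}a_b\,\langle x(b)/y(b)\rangle.$$
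* **(Sh)** For nonempty tuples $x',x''$ of total length $n$, the sum of $\langle x\rangle$ over all shuffles $x$ of $x'$ and $x''$ is zero.

The hypothesis in (D) ensures that all entries on its right side are nonzero. Put $\mathcal H_n(K)=H_1(GL_n(K);\mathrm{St}^2(K^n))$.

**Proposition 4.1.** *If $\mathcal H_a(K)$ is $p$-divisible for $1\le a<n$, then $\mathcal H_n(K)/p$ is a quotient of $\mathcal C_n(K)/p$.*

*Proof.* Let $V=K^n$. Let $P(V)$ be free abelian on the ordered bases $(v)$, and let $\mathrm{Rel}(V)$ be the kernel of the surjection $I:P(V)\to\mathrm{St}^2(V)$. The module $P(V)$ is free of rank one over $\mathbb Z[GL(V)]$, and $I$ is an isomorphism on coinvariants. Hence $\mathcal H_n(K)=\mathrm{Rel}(V)_{GL(V)}$.

For a functional $h$, let $s_h$ send a transverse frame $\mathbf L$ to $(\mathbf L/h)\in P(V)$, and every other frame to $0$. If all $x_i=h(v_i)$ are nonzero, then $(v)-s_hI(v)$ lies in $\mathrm{Rel}(V)$ by (4). Its class in the coinvariants depends only on $x$. Call this class $\langle x\rangle$.

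*Generation.* Given $\rho=\sum m_v(v)\in\mathrm{Rel}(V)$, choose $h$ nonzero on all vectors that occur. Since $\sum m_vI(v)=0$, we have $\rho=\sum m_v\big((v)-s_hI(v)\big)$.

*Relation (D).* By (4), the class $\langle x\rangle-\langle y\rangle$ is represented by
$$s_yI(e)-s_xI(e)=\sum_{b\in B(y)}a_b\big((b/y)-s_xI(b/y)\big).$$
The values of $x$ on the basis $b/y$ are $x(b)/y(b)$, which proves (D).

*Relation (Sh) modulo $p$.* Write $V=V'\oplus V''$ with bases $v',v''$, and let $h$ take the values $x',x''$ on them. Put $\rho'=(v')-s_hI(v')$ and $\rho''=(v'')-s_hI(v'')$. The map $s_h$ commutes with shuffle products, and so does $I$ by (3). The sum in (Sh) is therefore represented by
$$(v')*(v'')-s_hI(v')*s_hI(v'')=\rho'*(v'')+s_hI(v')*\rho''.$$
Shuffling with a fixed basis of $V''$ is a $GL(V')$-equivariant map $\mathrm{Rel}(V')\to\mathrm{Rel}(V)$. It induces a homomorphism $\mathcal H_{\dim V'}(K)\to\mathcal H_n(K)$, whose image lies in $p\mathcal H_n(K)$ by hypothesis. The same holds with $V'$ and $V''$ exchanged. So both terms vanish modulo $p$. ∎

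## 5. The symbol

Let $E\subset K$ be fields. Write $\Lambda_0=K^\times/E^\times$ additively, let $[x]$ be the class of $x$, and put $[0]=0$. Formula (2) now defines $I(x)\in\Lambda_0^{\otimes n}$. Let $Q_n(K/E)$ be the quotient of $\Lambda_0^{\otimes n}$ by all shuffle products of two tensors of positive length.

**Proposition 5.1.** *The rule $\langle x\rangle\mapsto I(x)$ defines a homomorphism $S:\mathcal C_n(K)\to Q_n(K/E)$.*

*Proof.* For (Sh), take the identity (3) in $\mathbb Q^n$. Substitute $[x_i]$ for the line of $e_i$ and $[x_j-x_i]$ for the line of $e_j-e_i$. This is consistent because $-1\in E^\times$, and it expresses the sum in (Sh) as $I(x')*I(x'')$.

For (D), introduce a variable $s$. Let $\Lambda_1\subset K(s)^\times/E^\times$ be the free abelian group on the classes $[s+\alpha]$, $\alpha\in K$, and put $\Lambda=\Lambda_1\oplus\Lambda_0$. Let $\nu$ denote the order of vanishing at $s=-\alpha$, and set
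$$r_\alpha([f]\otimes[g])=\big[\big(g^{\nu(f)}/f^{\nu(g)}\big)(-\alpha)\big]\in\Lambda_0.$$
These maps are alternating and satisfy the hypotheses of Lemma 3.2.

They also satisfy the hypothesis of Lemma 3.1 for any tuple $z$ of polynomials of degree at most one in $s$. Indeed, put $f=z_b-z_a$ and $g=z_c-z_b$. If $f$, $g$ and $f+g$ are nonzero, then
$$T(a,b,c)=-r_\alpha\big([f/(f+g)]\otimes[g/(f+g)]\big)=0,$$
by the Steinberg relation for the tame symbol. If one of the three is zero, the other two have the same class, and $T=0$ because $r_\alpha$ is alternating. So every such $I(z)$ is flat.

Write the normal part of $I(x+sy)$ as
$$\sum_{k=0}^n\ \sum_{\alpha\in K^k}[s+\alpha_1]\otimes\dots\otimes[s+\alpha_k]\otimes\eta_\alpha,\qquad\eta_\alpha\in\Lambda_0^{\otimes(n-k)}.$$
By (P1) and (P2), the term indexed by $\alpha$ is the normal part of the flat tensor $I(s+\alpha)*\eta_\alpha$, where $s+\alpha=(s+\alpha_1,\dots,s+\alpha_k)$. Lemma 3.2 gives
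$$I(x+sy)=\sum_\alpha I(s+\alpha)*\eta_\alpha.$$

Let $\pi_\infty,\pi_0:\Lambda\to\Lambda_0$ take the leading Laurent coefficient at $s=\infty$ and at $s=0$, respectively, and apply them to tensors letter by letter. Both are the identity on $\Lambda_0$, and $\pi_\infty$ is the projection along $\Lambda_1$. Reading off the terms $k=0$ and $k=n$, we obtain
$$I(x+sy)\equiv\pi_\infty I(x+sy)+\sum_{b\in B(y)}a_b\,I\big(s+x(b)/y(b)\big)\pmod{\text{shuffle products}}.\tag5$$

Suppose that a homomorphism $\pi$ satisfies $\pi[z_i]=[w_i]$ for all $i$, and $\pi[z_j-z_i]=[w_j-w_i]$ whenever $w_i\ne w_j$. Then $\pi I(z)=I(w)$. This follows from (2) by induction, since $w_i=w_{i+1}$ implies $w^{(i)}=w^{(i+1)}$. In particular
$$\pi_\infty I(x+sy)=I(y),\qquad\pi_0I(x+sy)=I(x),\qquad\pi_0I(s+\alpha)=I(\alpha)$$
for $\alpha\in(K^\times)^n$. Applying $\pi_0$ to (5) proves (D). ∎

## 6. Homotopy invariance and divisibility

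**Theorem 6.1.** *Let $E$ be algebraically closed and $K=E(t)$. Then the following sequence is exact:*
$$\mathcal C_n(E)\longrightarrow\mathcal C_n(K)\xrightarrow{\ S\ }Q_n(K/E)\longrightarrow0.$$

*Proof.* For $g\in K^\times$ put $\{g\}=\langle g,\dots,g\rangle$. Relation (D) for the pair $(gx,x)$, together with (4), gives
$$\langle gx\rangle=\langle x\rangle+\{g\}.\tag6$$
In particular $g\mapsto\{g\}$ is a homomorphism.

For $d\ge1$, let $M_d\subset\mathcal C_n(K)$ be generated by all $\{g\}$ and by all $\langle f\rangle$ whose entries are polynomials of degree at most $d$. By (6), the $M_d$ exhaust $\mathcal C_n(K)$.

*Step 1: normalisation.* Let $f$ have polynomial entries of degree at most $d$, and let $a\in E$ satisfy $f_i(a)\ne0$ for all $i$. Apply (D) with $x=f$ and $y=(f_1(a),\dots,f_n(a))$. Modulo the image of $\mathcal C_n(E)$, this writes $\langle f\rangle$ as a combination of symbols $\langle\varphi\rangle$ with polynomial entries satisfying
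$$\deg\varphi_i\le d,\qquad\varphi_i(a)=1\quad\text{for all }i.$$

*Step 2: lowering the degree.* Take such a $\varphi$, with $d\ge2$. If $\varphi_i$ is nonconstant, let $\ell_i$ be a linear factor of it, scaled so that $\ell_i(a)=1$. Otherwise put $\ell_i=1$. Make the same choice for equal entries, so that (D) applies with $x=\varphi$ and $y=\ell$.

By (P1), every entry on the right side of this relation has the form
$$\frac{\varphi_i}{\ell_i}\qquad\text{or}\qquad\frac{\varphi_j-\varphi_i}{\ell_j-\ell_i}.$$
In the second case the denominator is a nonzero constant multiple of $t-a$, and the numerator vanishes at $a$. So in both cases the entry is a polynomial of degree at most $d-1$. Since $\langle\ell\rangle\in M_1$, we get $M_d=M_{d-1}$. Hence $\mathcal C_n(K)=M_1$.

*Step 3: linear entries.* Let $\xi\in\mathcal C_n(K)$, and write it using finitely many generators of $M_1$. Choose $a\in E$ at which none of their polynomial entries vanishes, and put $u=1/(t-a)$. Step 1 replaces the linear tuples by tuples with entries
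$$1+w_i(t-a)=(u+w_i)/u,\qquad w_i\in E.$$
Moreover, $K^\times$ is generated by $E^\times$ and the elements $u+c$ with $c\in E$. By (6), $\xi$ is therefore an element coming from $\mathcal C_n(E)$ plus an integer combination of symbols
$$\langle u+w\rangle=\langle u+w_1,\dots,u+w_n\rangle,\qquad w\in E^n.\tag7$$

The group $K^\times/E^\times$ is free on the classes $[u+c]$. By (Sh) there is a homomorphism
$$T_u:Q_n(K/E)\to\mathcal C_n(K),\qquad[u+w_1]\otimes\dots\otimes[u+w_n]\mapsto\langle u+w\rangle.$$
The letters $[w_j-w_i]$ are zero, so (P2) gives $ST_u=\mathrm{id}$. Also, $S$ kills the image of $\mathcal C_n(E)$. We have shown that $\xi=\xi_0+T_u(q)$ for some $q$ and some $\xi_0$ in that image. Then $q=S(\xi)$, and exactness follows. ∎

Fix a prime $p$ and write $\bar{\mathcal C}(K)=\mathcal C_n(K)/p$.

**Corollary 6.2 (rigidity).** *Let $E\subset\Omega$ be algebraically closed fields. Any two $E$-embeddings $E(t)\to\Omega$ induce the same map $\bar{\mathcal C}(E(t))\to\bar{\mathcal C}(\Omega)$.*

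*Proof.* The embeddings extend to an algebraic closure of $E(t)$. By Step 3, it suffices to show that each symbol (7) comes from $\bar{\mathcal C}(E)$ after a finite extension of $E(t)=E(u)$.

Adjoin $z$ with $z^p=u+w_1$. The resulting field $E(z)$ is again a rational function field. In $Q_n(E(z)/E)$ we have
$$S\langle u+w\rangle=p\,[z]\otimes[u+w_2]\otimes\dots\otimes[u+w_n].$$
By Theorem 6.1 for $E(z)$, the symbol $\langle u+w\rangle$ lies in the image of $\mathcal C_n(E)$ plus $p\,\mathcal C_n(E(z))$. ∎

**Theorem 6.3.** *If $F$ is algebraically closed, then $\mathcal C_n(F)$ and $\mathcal H_n(F)$ are divisible for all $n\ge1$.*

*Proof.* Let $\Omega\supset F$ be algebraically closed of infinite transcendence degree over $F$. Call $x\in\Omega^n$ *generic* if its entries are algebraically independent over $F$.

Two generic tuples differing in one entry have the same class in $\bar{\mathcal C}(\Omega)$. This is Corollary 6.2, with $E$ the algebraic closure of the field generated over $F$ by the other entries. Any two generic tuples are linked by such changes, through a third tuple independent of both. So all generic tuples have the same class $\gamma$.

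Let $y\in(F^\times)^n$ and let $x$ be generic. Each $b\in B(y)$ is a basis of $\mathbb Z^n$, so $x(b)/y(b)$ is generic too. By (D) and (4),
$$\langle y\rangle=\gamma-\sum_{b\in B(y)}a_b\,\gamma=0\quad\text{in }\bar{\mathcal C}(\Omega).$$

This vanishing uses finitely many instances of (D) and (Sh). Consider the $F$-subalgebra of $\Omega$ generated by the entries occurring in them, their inverses, and the inverses of their nonzero differences. By the Nullstellensatz it has an $F$-homomorphism to $F$. This homomorphism fixes $y$ and carries each of these instances to an instance over $F$. Hence $\langle y\rangle=0$ in $\bar{\mathcal C}(F)$.

So $\mathcal C_n(F)$ is $p$-divisible for every $p$. Proposition 4.1 and induction on $n$ give the same for $\mathcal H_n(F)$. ∎

## 7. Consequences for $E_\infty$-homology and stability

We use the following results. Facts (a) and (b) are in [GKRW, §§6.2, 6.4, 7.1]. Fact (c) is the cellular approximation theorem and skeletal spectral sequence of [GKRW′], in the form used in the proofs of [GKRW, Thms. 9.4 and 9.9].

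**(a)** For admissible $A$ there is a natural isomorphism
$$H^{E_2}_{n,d}(\mathbf R_\Bbbk)\cong H_{d-2n+2}(GL_n(A);\mathrm{St}^2(A^n)\otimes\Bbbk).$$

**(b)** $H^{E_2}_{n,d}(\mathbf N_\mathbb Z)$ is $\mathbb Z$ for $d=2n-2$ and zero otherwise. For an infinite field, $\mathbf R_\mathbb Z\to\mathbf N_\mathbb Z$ is an isomorphism on $H^{E_2}_{n,2n-2}$.

**(c)** Let $\Bbbk=\mathbb F_p$, and suppose that $H^{E_\infty}_{n,d}(\mathbf N_\Bbbk,\mathbf R_\Bbbk)=0$ for $d<f(n)$, where $f\geq1$. Then $\mathbf N_\Bbbk$ is obtained from $\mathbf R_\Bbbk$, up to equivalence, by attaching $E_\infty$-cells in bidegrees $(n,d)$ with $n\geq1$ and $d\ge f(n)$. Let $X$ be the corresponding sum of spheres. Put $W_{n,d}=H_d(GL_n(A),GL_{n-1}(A);\Bbbk)$, with $W_{0,*}=\Bbbk$ in degree zero. There is a convergent first-quadrant homological spectral sequence, preserving rank, with
$$E^1=W_{*,*}\otimes H_{*,*}(\mathbf E_\infty^+(X)).$$
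Here $\mathbf E_\infty^+(X)$ is the free unital $E_\infty$-algebra on $X$. The zeroth column is $W\otimes1$, and the abutment vanishes in positive rank.

**Lemma 7.1.** *Let $c\in\{0,1\}$. If $H^{E_2}_{n,d}(\mathbf N_\Bbbk,\mathbf R_\Bbbk)=0$ whenever $d<2n+c$, then the same holds for $E_\infty$-homology.*

*Proof.* This is the bar construction argument of [GKRW′, §14]. The reduced $j$-fold bar construction $B^j$ computes $E_j$-homology shifted by $j$. Suppose, for some $j\ge2$, that both $B^j(\mathbf R)$ and $B^j(\mathbf N)$ have homology only in degrees $\ge2n+j-2$, and that the cone of the map between them has homology only in degrees $\ge2n+j+c$. This holds for $j=2$.

The object $B^{j+1}$ has a natural filtration with quotients $\Sigma^r(B^j)^{\otimes r}$ for $r\ge1$. These have homology in degrees $\ge 2n+r(j-1)\geq 2n+j-1$. The cones of the maps between them have homology in degrees at least
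$$2n+r+(j+c)+(r-1)(j-2)\ge2n+j+1+c.$$
So the assumptions hold for $j+1$. Now let $j\to\infty$. ∎

**Proof of Theorem D(2).** The first assertion is Corollary 3.4. Reduction to a residue field sends $I(e)$ to $I(e)$, so it is an isomorphism on coinvariants. This is [GKRW, Conj. 7.8] for admissible rings.

By (a), the second sentence of (b) therefore holds for $A$. The long exact sequence gives $H^{E_2}_{n,d}(\mathbf N_\mathbb Z,\mathbf R_\mathbb Z)=0$ for $d<2n$, and Lemma 7.1 gives (1). In particular $H^{E_\infty}_{n,2n-2}(\mathbf R_\mathbb Z)\cong H^{E_\infty}_{n,2n-2}(\mathbf N_\mathbb Z)$ is the same as for an infinite field. It is $\mathbb Z$ for $n=1$, it is $\mathbb Z/\ell$ if $n>1$ is a power of a prime $\ell$, and it is zero otherwise. ∎

**Proof of Theorem A.** Divisibility is Theorem 6.3. By (a) and (b), the relative $E_2$-homology with coefficients in $\mathbb F_p$ vanishes for $d<2n$, and
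$$H^{E_2}_{n,2n}(\mathbf N_{\mathbb F_p},\mathbf R_{\mathbb F_p})\cong H_1(GL_n(F);\mathrm{St}^2(F^n)/p).$$
Both $\mathrm{St}^2(F^n)$ and its coinvariants are torsion-free, so this group is $\mathcal H_n(F)/p=0$. Apply Lemma 7.1 with $c=1$. ∎

**Proof of Theorem B (vanishing).** It suffices to take $m=p$ prime. By Theorem A we may apply (c) with $f(n)=2n+1$. The augmentation ideal of $\mathbf E_\infty^+(X)$ is $\bigoplus_{r\ge1}(X^{\otimes r})_{h\Sigma_r}$. Its homology lies in bidegrees $(n'',d'')$ with $n''\ge1$ and $d''\ge2n''+1$.

Assume inductively that $W_{n',d'}=0$ for $d'<2n'$ and $n'<n$. Then in rank $n$ the positive columns vanish in total degrees $\le2n$. For $d<2n$, the group $W_{n,d}$ in the zeroth column therefore receives no differential, and it supports none. The abutment is zero, so $W_{n,d}=0$. ∎

**Proof of Corollary C, and of optimality in Theorem B.** By Theorem B, the map $BGL_n(\mathbb C)^\delta\to BGL_\infty(\mathbb C)^\delta$ is an isomorphism on mod $m$ homology in degrees $\le2n$. The same is true of $BU(n)\to BU$. Suslin [S] proved that $BGL_\infty(\mathbb C)^\delta\to BU$ is a mod $m$ homology isomorphism. This proves the corollary for $GL_n$.

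The map $H_{2n}(BU(n-1);\mathbb Z/m)\to H_{2n}(BU(n);\mathbb Z/m)$ is not onto. By what we have just proved, neither is the corresponding map for the discrete groups. So the range in Theorem B is optimal.

For $SL_n$, it suffices to show that the pair $(BSL_n(\mathbb C),BSL_n(\mathbb C)^\delta)$ has no mod $p$ homology in degrees $\le2n+1$, for each prime $p$. The map $B(\mathbb C^\times)^\delta\to B\mathbb C^\times$ is a mod $p$ homology isomorphism [M], and its target is simply connected. Let $Y$ be the homotopy pullback of $\det:BGL_n(\mathbb C)\to B\mathbb C^\times$ along it. Then $Y\to BGL_n(\mathbb C)$ is a mod $p$ homology isomorphism. As $BU(n)$ has no odd homology, the pair $(Y,BGL_n(\mathbb C)^\delta)$ has no mod $p$ homology in degrees $\le2n+1$.

This pair fibres over $B(\mathbb C^\times)^\delta$ with fibre pair $(BSL_n(\mathbb C),BSL_n(\mathbb C)^\delta)$. Every element of $GL_n(\mathbb C)$ is a scalar times an element of $SL_n(\mathbb C)$. So $\mathbb C^\times$ acts trivially on the homology of both fibres, and hence unipotently on their relative homology. The lowest nonzero relative group thus has nonzero coinvariants. These survive in the Serre spectral sequence, so its degree is at least $2n+2$. ∎
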